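\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notations}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathfrak D}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Fukaya's conjecture for K3 surfaces]{Fukaya's conjecture on quantum corrections for K3 surfaces: convergence of the sum over gradient trees}
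\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fukaya conjectured that the semi-flat complex structure over an affine surface with singularities can be corrected, by a solution of the Kodaira--Spencer equation concentrated on gradient trees, so that it extends across the singular fibres. Non-archimedean and formal versions are known. We prove a version over $\C$, for the base of any elliptic K3 surface with nodal singular fibres and any generic phase. The main step is that the Kontsevich--Soibelman scattering diagram converges. In particular, counts of tropical discs grow at most exponentially with the area.
\end{abstract}

\maketitle

\section{Introduction}

Witten \cite{witten} replaced the de Rham differential by $d+t\,df\wedge$ and found that for large $t$ it detects the gradient lines of $f$. Fukaya \cite{fukaya} proposed two nonlinear extensions. The first concerns the wedge product and was proved in \cite{clm1}. Ma \cite{ma} extended it to manifolds with a circle action, where homological perturbation produces gradient trees that jump. We treat the second, which concerns mirror symmetry, also by a sum over gradient trees.

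Let $B$ be an integral affine surface with focus-focus singularities. Over its smooth part there is a torus bundle $X_t$ with a semi-flat complex structure, which does not extend over the singular points. On each Fourier mode along the fibres, $\bar\partial$ is the Witten differential of a multivalued function on $B$. Fukaya conjectured that for large $t$ the equation
\begin{equation}\label{eq:ks}
\bar\partial\,\Xi_t=\tfrac12[\Xi_t,\Xi_t]
\end{equation}
has a solution whose complex structure does extend, and whose modes concentrate on gradient trees with leaves at the singular points.

Kontsevich--Soibelman \cite{ks} organized these trees into a scattering diagram and used it to construct K3 surfaces over a non-archimedean field. Gross--Siebert \cite{gs} constructed formal families in all dimensions. Chan--Leung--Ma derived scattering diagrams from \eqref{eq:ks}, first locally \cite{clm2} and then globally \cite{clm3}, and so proved a reformulation of the conjecture over formal power series. None of these constructions needs a bound on the number of trees. Two further results bear on convergence. Ruddat--Siebert \cite{rs} proved that the Gross--Siebert family is analytic, by computing its periods and without bounding its wall functions. Kontsevich--Soibelman \cite{ks2} proved that analyticity is an open and closed condition on stability data. To our knowledge, convergence of the scattering diagram on the base of a K3 surface has remained open. We prove it and deduce the conjecture in the following form.

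\begin{theorem}[=Theorem \ref{thm:main}]
Let $B$ be the base of an elliptic K3 surface with $24$ nodal fibres, with the affine structure of a generic phase. For all large $t$ the scattering diagram on $B$ converges absolutely. It determines a smooth solution $\Xi_t$ of \eqref{eq:ks} outside shrinking discs about the singular points, whose complex structure compactifies to a K3 surface. Away from the trees of mass at most $L$ we have $\Xi_t=O(e^{-L't})$ for every $L'<L$. Along each wall, $\Xi_t$ is given to all exponential orders by the tree counts.
\end{theorem}

\subsection{The weights $N_\gamma$}
The diagram attaches to a point $b$ and a relative homology class $\gamma$ a rational number $N_\gamma(b)$. It is a weighted count of the gradient trees of class $\gamma$ with root at $b$, also called tropical discs. Their mass $M_\gamma(b)$ is the area of the corresponding disc.

There are two obstacles to bounding $N_\gamma$. First, a vertex contributes the determinant of its two incoming charges, so the obvious recursion gives only factorial bounds. We show that the number of trees through given lines in the plane is at most a sum over spanning trees of a complete graph, which Cayley's formula evaluates.

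Second, the walls leaving a singular point have arbitrarily small mass and cannot be treated as a perturbation. Crossing such a wall is a transformation by the complexified circle action near the nodal fibre. We build it into the tree sum as a \emph{jump}, which resembles the jumps in \cite{ma}. An a priori estimate, in which the mass plays the part of the Agmon distance in \cite{clm1,ma}, then turns the local bounds into a global one.

\begin{corollary}
There is $\tau>0$, independent of the generic phase, such that $|N_\gamma(b)|\le 2e^{\tau M_\gamma(b)}$ on every wall.
\end{corollary}

\begin{remark}
Lin \cite{lin} identifies counts of tropical discs on K3 surfaces with open Gromov--Witten invariants. Exponential growth is the type of bound required by the integral equations of \cite{gmn} and their application to K3 metrics in \cite{ktz}. We prove nothing about holomorphic discs or metrics here. Also, our $\Xi_t$ is normalized by an averaging condition, and we do not claim that it lies in the Hodge gauge $\bar\partial^*\Xi_t=0$.
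\end{remark}

Section \ref{sec:setup} sets up the semi-flat structure and the scattering diagram, and states Theorem \ref{thm:main}. Section \ref{sec:count} counts trees in the plane, Sections \ref{sec:hpl} and \ref{sec:apriori} prove convergence, and Section \ref{sec:glue} constructs the K3 surface.

\section{Witten's deformation and the semi-flat complex structure}\label{sec:setup}

Let $S\to B=\mathbb P^1$ be an elliptic K3 surface with holomorphic symplectic form $\Omega$, whose singular fibres are $24$ nodal curves over $\Delta\subset B$. Put $B_0=B\setminus\Delta$ and fix a phase $\vartheta\in\R/2\pi\Z$.

\subsection{The semi-flat structure}
On $B_0$ we have the local systems $\Gamma_b=H_2(S,S_b;\Z)$ and $\Lambda_b=H_1(S_b;\Z)$, and the surjection $\partial:\Gamma\to\Lambda$. Elements of either are called charges. We always write $m=\partial\gamma$, $m'=\partial\gamma'$, and so on. Set
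$$Z_\gamma=e^{-i\vartheta}\int_\gamma\Omega,\qquad M_\gamma=\re Z_\gamma .$$
The function $Z_\gamma$ is holomorphic, and $dZ_\gamma$ depends only on $m$. We choose the sign of the intersection form so that $\varpi=dZ_f/dZ_e$ has positive imaginary part whenever $\pair ef=1$.

Near $p\in\Delta$, let $e$ denote both the Lefschetz thimble and its boundary, and choose $f$ with $\pair ef=1$. Then $u=Z_e$ is a coordinate centred at $p$, and $\varpi-\frac1{2\pi i}\log u$ is holomorphic at $p$. Counterclockwise continuation sends $\gamma$ to $\gamma+\pair em e$. We fix a smooth metric on $B$ which equals $|du|^2$ near each $p$.

\begin{definition}
For $t>0$, let $X_t\to B_0$ be the bundle with fibres $\Hom(\Lambda_b,\R/2\pi\Z)\ni\theta$. Its complex structure is the one for which the functions
$$z^\gamma=e^{w_\gamma},\qquad w_\gamma=-tM_\gamma+i\theta(m)$$
are holomorphic.
\end{definition}

Locally, $w$ is an open embedding of $X_t$ into
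$$\mathcal T=\{w\in\Hom(\Gamma,\C/2\pi i\Z): w_\gamma=-tM_\gamma\text{ whenever }\partial\gamma=0\}\cong(\C^*)^2,$$
which has the symplectic form $dw_e\wedge dw_f$. Let $\partial_m$ be the invariant vector field with $\partial_mw_{\gamma'}=\pair m{m'}$. We identify $z^\gamma$, for $m\ne0$, with its Hamiltonian field $z^\gamma\partial_m$, so that
$$[z^\gamma,z^{\gamma'}]=\pair m{m'}z^{\gamma+\gamma'}.$$
For a function $a$ on the base we have
$$\bar\partial\big(ae^{i\theta(m)}\big)=(da+ta\,dM_\gamma)^{0,1}e^{i\theta(m)},$$
which is Witten's differential for $M_\gamma$. Our convention for a Beltrami differential $\Xi$ is that the new holomorphic functions satisfy $\bar\partial F=\Xi(F)$.

\subsection{Gradient lines and the scattering diagram}
Define local coordinates $q\in\Lambda_\R$ on $B_0$ by $\pair qm=\im Z_\gamma+\text{const}$. From now on ``straight'' refers to these coordinates. Along a straight line with velocity $m=\alpha e+\beta f$ one computes
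\begin{equation}\label{eq:speed}
\frac{dZ_\gamma}{ds}=\frac{|\alpha+\beta\varpi|^2}{\im\varpi}>0 .
\end{equation}
Such a line is a gradient line of $M_\gamma$ for the metric $\im\varpi\,|dZ_e|^2$.

\begin{definition}
The phase $\vartheta$ is \emph{generic} if $e^{-i\vartheta}\int_\gamma\Omega\notin\R_{>0}$ for all $p\in\Delta$ and $\gamma\in H_2(S,S_p;\Z)$. This excludes countably many phases, and we assume it from now on.

Consider the countably many lines $\{\im Z_\gamma=0\}$ with $m\neq0$. A \emph{joint} is a point where two of them cross. A point is \emph{generic} if it lies on none of them. A straight segment is \emph{generic} if it is transverse to all of them and has no joint in its interior.
\end{definition}

A \emph{wall} is a forward gradient line of $M_\gamma$ along which $Z_\gamma>0$, together with a weight $N\in\eps\mathbb Q[\eps]$. Its \emph{mass} at $b$ is $M_\gamma(b)$. The formal variable $\eps$ counts leaves, and the exponent of $\eps$ is called the order. Crossing the wall in the direction of increasing $\pair mq$ acts on functions by $\exp(Nz^\gamma\partial_m)$.

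By genericity no wall runs into $\Delta$. The norm $|dZ_\gamma|$ is bounded below for $m\ne0$. Hence the part of a wall with mass at most $L$ has finite length.

\begin{definition}[\cite{ks}]\label{def:diagram}
The \emph{initial walls} leave each $p\in\Delta$ along the rays $\pm u>0$. They have charges $\pm ke$ and weights $(-1)^{k-1}\eps^k/k^2$, for $k\ge1$. The \emph{scattering diagram} $\D$ is obtained by adding walls that start at joints, so that $\D$ is \emph{consistent}. This means that for all $b\in B_0$, $n$ and $L$, the ordered product along a small loop about $b$ is trivial modulo $\eps^{n+1}$ and modulo the $z^\gamma$ with $M_\gamma(b)>L$. For $b$ not a joint, $N_\gamma(b)\in\mathbb Q[[\eps]]$ is the total weight of the walls of charge $\gamma$ through $b$.
\end{definition}

We recall why this makes sense. In the logarithm of the product about $b$, the coefficient of $\eps^nz^\gamma$ is, up to sign, the change in the $\eps^n$-coefficient of $N_\gamma$ across $b$, plus commutator terms. Thus:
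\begin{itemize}
\item[(U)] In a consistent diagram, the change of the $\eps^n$-coefficient of $N_\gamma$ across $b$ is determined by the adjacent walls of lower order and smaller mass.
\end{itemize}
One adds walls that produce this change, by induction on $n$. For given $n$ and $L$ this involves finitely many segments. Each wall is the root edge of a gradient tree with leaves in $\Delta$.

\subsection{Relation with complex structures}
Let $\mathcal W_L$ be the closure of the set of $b$ such that $N_\gamma(b)\ne0$ for some $\gamma$ with $M_\gamma(b)\le L$. Let $B_t$ be the complement of the discs $|u|\le2t^{-1/4}$ about $\Delta$. Fix smooth probability densities $K_t(b,\cdot)$ on $B$, supported within distance $t^{-1/2}$ of $b$, each of whose derivatives is bounded by a power of $t$. Put
$$\mathcal Y=\{(U,V,z)\in\C^2\times\C^*: UV=1+z\}.$$

\begin{theorem}\label{thm:main}
There is $\tau>0$ such that the following holds for every generic phase.
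\begin{enumerate}
\item Each $\mathcal W_L$ is a finite graph and each $N_\gamma(b)$ is a polynomial in $\eps$. Put $\eps=1$. Then $|N_\gamma(b)|\le2e^{\tau M_\gamma(b)}$, and for every compact generic segment in $B_0$ with interior $I$,
$$\sum_{b\in I}\sum_\gamma|N_\gamma(b)|\,e^{-\tau M_\gamma(b)}<\infty .$$
\item For all large $t$ there is a smooth solution $\Xi_t$ of \eqref{eq:ks} on $X_t|_{B_t}$. The deformed complex structure has an atlas whose transition maps are the convergent ordered products of $\D$. Attaching $24$ compact domains in $\mathcal Y$ turns it into a K3 surface.
\item Over compact subsets of $B_0\setminus\mathcal W_L$, the form $\Xi_t$ and all its derivatives are $O(e^{-L't})$ for every $L'<L$.
\item Let $b\in B_0$ be a point of a wall with primitive direction $m_0$, and not a joint. Put
$$v=\sum_{k\ne0}\ \sum_{\partial\gamma=km_0}|k|\,N_\gamma(b)\,z^\gamma\,\partial_{m_0}.$$
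Let $\chi_t$ be the smoothing by $K_t$ of the indicator function of $\pair{m_0}{q-q(b)}>0$. Then over the ball of radius $t^{-1/2}$ about $b$, for every $L$,
$$\Xi_t=\frac{\bar\partial\chi_t\otimes v}{1+v(\chi_t)}+O(e^{-Lt}).$$
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Enumerative results}\label{sec:count}
We work in $\R^2$ with the Euclidean norm, and $\pair\cdot\cdot$ is the determinant. Fix nonzero $m_1,\dots,m_k\in\Z^2$ with nonzero sum $m$, and \emph{moments} $\mu_1,\dots,\mu_k\in\R$.

A \emph{flow tree} is a rooted binary tree with leaves labelled $1,\dots,k$, mapped to the plane as follows.
\begin{itemize}
\item The $i$th leaf edge comes from infinity along the line $\pair{m_i}q=\mu_i$.
\item Every edge has positive length. Its velocity, or charge, is the sum of the $m_i$ over the leaves preceding it.
\item At each vertex the two incoming charges $m',m''$ are not parallel.
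\end{itemize}
Its multiplicity is $\Mult=\prod_{\text{vertices}}|\pair{m'}{m''}|$. Moments add at vertices. So a combinatorial type has at most one realization, whose vertices depend linearly on $\mu$, and it is realized for an open set of $\mu$.

We use two published results.

\begin{theorem}[\cite{ak}]\label{thm:ak}
Let $E$ be the set of pairs $i<j$ in $\{1,\dots,k\}$, and let $\mathcal L=\{(a_i-a_j)_{i<j}:a\in\C^k\}\cap(\C^*)^E$. In the max convention, $\trop\mathcal L$ is a union of cones of multiplicity one, indexed by rooted binary trees with labelled leaves. The cone of a tree consists of the vectors $s_{ij}=s_{v(i,j)}$, where $v(i,j)$ is the vertex at which the leaves $i$ and $j$ merge, and the real numbers $s_v$ increase weakly towards the root.
\end{theorem}

\begin{theorem}[\cite{st}]\label{thm:st}
Let $\mathcal V\subset(\C^*)^E$ be irreducible of dimension $d$, and let $\alpha:(\C^*)^E\to(\C^*)^d$ be a homomorphism with matrix $\mathsf A$. If $\mathsf A(\trop\mathcal V)$ has dimension $d$, then $\alpha|_{\mathcal V}$ is dominant. Its degree is the number of points of $\trop\mathcal V$ in a generic fibre of $\mathsf A$, each counted with the multiplicity of its cone times the absolute determinant of $\mathsf A$ on the lattice of that cone.
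\end{theorem}

The next lemma bounds the tropical counts of \cite{gps}. For lines in two directions, a link between these counts and spanning trees appears in \cite{rsw} through quiver moduli. We need arbitrary directions, which need not lie in a half-plane.

\begin{lemma}\label{lem:cayley}
For every $\mu$, the sum of $\Mult$ over all flow trees is at most
$$|m_1|\cdots|m_k|\,\big(|m_1|+\dots+|m_k|\big)^{k-2}.$$
\end{lemma}

\begin{proof}
We may assume that $k\ge2$ and that a flow tree exists. By openness we may take $\mu$ generic. Put $\kappa_{ij}=\pair{m_i}{m_j}$.

Every root edge lies on the line $\pair mq=\sum\mu_i$. Fix a point $q_0$ of this line, and parametrize a flow tree by time so that its root edge is $q_0+sm$. If the leaves $i$ and $j$ merge at time $s_{ij}$, then the path from leaf $i$ to the root is
$$q_0+sm+\sum_{j\ne i}\max(s_{ij}-s,0)\,m_j .$$
Pairing with $m_i$ for $s\ll0$ gives
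\begin{equation}\label{eq:moments}
\sum_{j\ne i}\kappa_{ij}s_{ij}=c_i,\qquad c_i=\mu_i-\pair{m_i}{q_0},\qquad\sum_ic_i=0 .
\end{equation}
Let $\mathsf A:\Z^E\to\{c\in\Z^k:\sum c_i=0\}$ be the map on the left. By Theorem \ref{thm:ak}, distinct flow trees give distinct points of $\trop\mathcal L\cap\mathsf A^{-1}(c)$.

The $s_v$ are lattice coordinates on a cone. Let $F'_v$ and $F''_v$ be the sets of leaves merging at $v$. The sums $\sum_{i\in F'_v}c_i$ are lattice coordinates on the target. Summing \eqref{eq:moments} over $F'_v$ gives $\pair{m'}{m''}s_v$ plus terms involving only later vertices. So $\mathsf A$ is triangular on the cone, with absolute determinant $\Mult$. By Theorem \ref{thm:st}, our sum is at most $\deg\alpha|_{\mathcal L}$, where $\alpha$ has matrix $\mathsf A$.

This degree is the number of points, all transverse, in which $\mathcal L$ meets a generic fibre $G$ of $\alpha$. Take closures in $(\mathbb P^1)^E$. Transverse points persist under a small generic translation by $\mathrm{PGL}_2^E$, and such a translation makes the whole intersection transverse. Hence the degree is at most $[\overline{\mathcal L}]\cdot[\overline G]$.

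For $F\subset E$ with $|F|=k-1$, the projection $\mathcal L\to(\C^*)^F$ is birational if $F$ is a spanning tree of the complete graph, and is not dominant otherwise. Therefore
$$[\overline{\mathcal L}]=\sum_{F\text{ spanning tree}}[(\mathbb P^1)^F\times\mathrm{pt}].$$
A generic $(\mathbb P^1)^F\times\mathrm{pt}$ meets $\overline G$ in $|\det\mathsf A_F|$ points, where $\mathsf A_F$ consists of the columns indexed by $F$. Column $ij$ is $\kappa_{ij}$ times the difference of the $i$th and $j$th basis vectors, so $|\det\mathsf A_F|=\prod_{ij\in F}|\kappa_{ij}|$. Finally $|\kappa_{ij}|\le|m_i||m_j|$, and Cayley's formula gives
$$\sum_F\prod_{ij\in F}|m_i||m_j|=\prod_i|m_i|\Big(\sum_i|m_i|\Big)^{k-2}.\qedhere$$
\end{proof}

\subsection{Homological perturbation with jumps}\label{sec:hpl}

\subsubsection{Charts}
Near $p\in\Delta$, trivialize $\Gamma$ off the ray $u<0$. Write $q=q_1e+q_2f$, with
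$$q_1=\im\big(Z_f-Z_f(p)\big),\qquad q_2=-\im u .$$
Both functions are continuous across the cut, and $\partial q_1/\partial\re u=\im\varpi>0$. So $q$ is a homeomorphism onto a neighbourhood of $0$. We call it a \emph{singular chart}. It is the usual device of moving a singularity along its invariant line \cite{ks,ghk}.

Suppose a charge $\gamma$ with $\ell=|\pair em|>0$ moves with velocity $m$ across the line $q_2=0$. On the half-line $q_1>0$, the initial walls multiply $z^\gamma$ by $(1+\eps z^e)^\ell$. On $q_1<0$ they multiply it by $(1+\eps z^{-e})^\ell$, and the monodromy contributes $z^{\ell e}$. Thus
\begin{equation}\label{eq:jump}
z^\gamma\longmapsto
\begin{cases}
(1+\eps z^e)^{\ell}\,z^\gamma,& q_1>0,\\
(\eps+z^e)^{\ell}\,z^\gamma,& q_1<0.
\end{cases}
\end{equation}

\begin{notation}
Choose finitely many charts: one singular chart at each $p\in\Delta$, and \emph{regular} charts $q$ in $B_0$. In each, identify $\Lambda$ with $\Z^2$, using $e=(1,0)$ and $f=(0,1)$ in singular charts. Let $Q_s=\{|q|_\infty\le sa\}$ for $1\le s\le3$, where $a>0$ depends on the chart. We arrange that the interiors of the squares $Q_1$ cover $B$, that the regular squares $Q_3$ lie in $B_0$, and that the singular squares $Q_3$ are disjoint.

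A \emph{slab} is the segment $q_2=0$ of a singular square $Q_3$, together with the initial walls leaving its centre. Let $N^\circ_\gamma$ be $N_\gamma$ minus the contribution of the slabs.

In this subsection and the next, the constants $c,C>0$ depend only on the charts. The charts can be chosen to vary continuously with $\vartheta$ near any phase, so these constants can be taken independent of $\vartheta$.
\end{notation}

\subsubsection{The sum over trees}
Fix a chart and a square $Q=Q_s$, $2<s<3$, whose boundary consists of generic segments with generic endpoints. Fix $n$ and $L$, and work modulo $\eps^{n+1}$. Finitely many walls enter $Q$ with mass at most $L$. Group them by entry point and charge, and let $\gamma_i$, $N_i$, $M_i$, $\mu_i$ be their charges, total weights, masses and moments at entry. Choose smooth probability densities $\beta_i$ supported within $\delta$ of $\mu_i$.

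We solve the Maurer--Cartan equation $dA=\frac12[A,A]$ on $Q$ in the form
$$A=\sum_\gamma\rho_\gamma\,d\pair mq\;z^\gamma .$$
We have $d\rho\wedge d\pair mq=(m\cdot\nabla\rho)\vol$ and $d\pair{m'}q\wedge d\pair{m''}q=\pair{m'}{m''}\vol$. So the equation reads
\begin{equation}\label{eq:kinetic}
m\cdot\nabla\rho_\gamma=\frac12\sum_{\gamma'+\gamma''=\gamma}\pair{m'}{m''}^2\rho_{\gamma'}\rho_{\gamma''}.
\end{equation}
Near the $i$th entry point we prescribe the inflow $N_i\beta_i(\pair{m_i}q)$ for $\rho_{\gamma_i}$, and there is no other inflow. In a singular chart we impose \eqref{eq:jump} on the terms $\rho_\gamma z^\gamma$ as they cross the slab. The restriction of $d\pair mq$ to the slab depends only on $\pair em$. So this condition says that the two restrictions of $A$ to the slab differ by the slab's automorphism.

Let $H$ be integration along the backward gradient lines of $M_\gamma$, with the jumps \eqref{eq:jump}. On Fourier coefficients it is a homotopy operator for Witten's differential; without jumps, operators of this type are used in \cite{clm2}. The problem becomes
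$$A=A^{\rm in}+\tfrac12H[A,A],$$
where $A^{\rm in}$ is the freely propagated inflow. Iteration solves it by a finite sum over binary trees.

\begin{definition}
A \emph{flow tree with jumps} is defined like a flow tree, with the following changes. It lies in $Q$ and its leaves start on $\partial Q$. In a singular chart no vertex lies on the slab, and an edge of charge $\gamma$ which crosses the slab continues with charge $\gamma+je$, for some $0\le j\le\ell=|\pair em|$. The \emph{weight} of the tree is $\Mult$ times the coefficients of $z^{\gamma+je}$ in \eqref{eq:jump} at all crossings. We write $J$ for the sum of the numbers $j$.
\end{definition}

Moments are unchanged by jumps, since $\pair eq=0$ on the slab. Again a type has at most one realization for given moments.

\begin{lemma}\label{lem:trees}
The measure $\rho_\gamma\vol$ equals
$$\sum_{k\ge1}\frac1{k!}\sum_{i_1,\dots,i_k}N_{i_1}\cdots N_{i_k}\int_{\R^k}\sum_T\mathrm{weight}(T)\,[T]\ \prod_{l=1}^k\beta_{i_l}(\nu_l)\,d\nu_l .$$
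Here $T$ runs over the flow trees with jumps that have leaf charges $\gamma_{i_l}$, leaf moments $\nu_l$ and final charge $\gamma$, and $[T]$ is the time measure $ds$ on the last straight piece of $T$.
\end{lemma}

\begin{proof}
For $A^{\rm in}$ this is the identity $\vol=ds\wedge d\pair mq$. Suppose $\rho'\vol$ and $\rho''\vol$ are superpositions of time measures on segments of charges $m'$ and $m''$. Then
$$\pair{m'}{m''}^2\rho'\rho''\vol=|\pair{m'}{m''}|\,\rho'\rho''\,\big|d\pair{m'}q\wedge d\pair{m''}q\big|$$
is the corresponding superposition of point masses $|\pair{m'}{m''}|$ at their crossings. The operator $H$ sends a point mass to the time measure on the forward lines from that point, with the coefficients \eqref{eq:jump}. The lemma follows by induction on the tree. Summing over planar binary trees with a factor $\frac12$ per vertex is the same as summing over trees with labelled leaves with the factor $1/k!$.
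\end{proof}

The next lemma is in the spirit of \cite{clm2} and of the perturbation argument in \cite{gps}.

\begin{lemma}\label{lem:flux}
Let $b$ be an interior point of a generic segment $I\subset Q_1$, and let $M_\gamma(b)\le L$. For small $\delta$, integrate $\rho_\gamma\,|d\pair mq|$ over a short fixed piece of $I$ about $b$. Modulo $\eps^{n+1}$, the result is $N_\gamma(b)$ in a regular chart and $N^\circ_\gamma(b)$ in a singular chart.
\end{lemma}

\begin{proof}
Finitely many types occur in Lemma \ref{lem:trees}, and their vertices and jumps depend linearly on the moments. A type that occurs for arbitrarily small $\delta$ therefore stays within $O(\delta)$ of a limit tree with moments $\mu_{i_l}$, some of whose edges may have length zero. Along a limit tree $Z_\gamma>0$, since this holds at the leaves and is preserved by edges, vertices and jumps. By genericity, limit trees avoid the singular point.

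The limit trees and the slab form a finite graph. Near an interior point of an edge of this graph, only charges parallel to that edge occur in $A$. They commute with each other, and with the slab if the edge lies on it. So the flux of each $\rho_\gamma\,d\pair mq$ is constant along the edge, and the holonomy across the edge is that of walls with these fluxes as weights, together with the slab if present.

Since $d-\mathrm{ad}\,A$ is flat, these weights and the slab form a consistent diagram in $Q$. No joint lies on $\partial Q$, so its entering weights are the $N_i$. Like $\D$, it consists of the slab alone near the singular point. By (U) and induction on the order, it agrees with $\D$ up to mass $L$.
\end{proof}

\subsection{A priori estimate}\label{sec:apriori}
For a polynomial or series in $\eps$, let $|\cdot|$ denote the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem:jumps}
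Fix leaf charges $m_1,\dots,m_k$ and moments, and let $P=\sum|m_i|$. In every flow tree with jumps, the sum of $\ell$ over the crossings of the slab is at most $P$. In particular $J\le P$. Moreover
$$\frac1{k!}\sum_T|\mathrm{weight}(T)|\le e^{5P}.$$
\end{lemma}

\begin{proof}
Extend the leaves and the root straight to infinity. The number $\pair em$ is additive at vertices and unchanged by jumps. Hence the sum of $|\pair em|$ over the edges crossing a horizontal line that avoids the vertices does not depend on the height of the line. Far away, on a side to which the root does not go, only leaves contribute. This proves the first claim.

Now fix $J$, and add $J$ lines of charge $e$ at distinct small heights. Let $T$ have jumps $j_1,\dots,j_r$ with sum $J$. Distribute the new lines among the crossings, $j_a$ of them to the $a$th crossing, and let the crossing edge absorb them in the order in which it meets them. This gives $J!/\prod j_a!$ flow trees without jumps, each of multiplicity $\Mult(T)\prod\ell_a^{j_a}$. Different $T$ give different trees. Since $\binom\ell j\le\ell^j/j!$, Lemma \ref{lem:cayley} gives
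$$\frac1{k!}\sum_T|\mathrm{weight}(T)|\le\prod_i|m_i|\sum_{J\le P}\frac{(P+J)^{k+J-2}}{k!\,J!}\le e^P\,\frac{(2P)^k}{k!}\sum_J\frac{(2P)^J}{J!}\le e^{5P}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:agmon}
Suppose a flow tree with jumps reaches $b\in Q_1$ with charge $\gamma$. Then $M_\gamma(b)$ exceeds the sum of the masses of its leaves on $\partial Q$ by at least $c|m|$.
\end{lemma}

\begin{proof}
Mass is additive at vertices and increases along edges by \eqref{eq:speed}. It does not decrease at a jump: apart from relabelling by monodromy, a jump adds copies of $e$ where $u>0$ and copies of $-e$ where $u<0$. In $Q_2\setminus Q_1$, an edge of charge $m'$ gains mass at least $c|m'|$ per unit length.

For almost every $s\in(1,2)$, consider the connected part of the tree in $Q_s$ that contains the root. It is a tree with leaves on $\partial Q_s$. Let $P(s)$ be the sum of the norms of their charges. Lemma \ref{lem:jumps} applied to this part gives $|m|\le2P(s)$. By the coarea formula, the mass gained is at least a constant times $\int_1^2P(s)\,ds\ge|m|/2$.
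\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
The norms of a charge in two overlapping charts differ by a factor at most $C$. Put $\sigma=5C$ and
$$\mathbf N(L)=\sup_I\ \sum_{b\in I}\ \sum_{M_\gamma(b)\le L}|N^\circ_\gamma(b)|\,e^{\sigma|m|-\tau M_\gamma(b)},$$
where $I$ runs over the interiors of generic segments in all the squares $Q_1$. Clearly $\mathbf N(L)=0$ for $L\le0$.

Fix a chart, $I$, $n$ and $L$, and compute the weights on $I$ by Lemmas \ref{lem:trees} and \ref{lem:flux}. There are finitely many types. So for small $\delta$, Lemma \ref{lem:agmon} shows that every contributing type satisfies
\begin{equation}\label{eq:gain}
M_\gamma(b)\ge c|m|+\sum_lM_{i_l}.
\end{equation}
As $|m|\ge1$, only entering walls with $M_i\le L-c$ contribute. Put
$$W=\sum_{M_i\le L-c}|N_i|\,e^{5|m_i|-\tau M_i}.$$

The boundary $\partial Q$ is a union of at most $C$ generic segments lying in squares $Q_1$. Slabs can enter $Q$ only if the chart is regular. They then have $M_{\pm ke}\ge ck$ throughout $Q$, so for large $\tau$ they contribute at most $Ce^{-c\tau}$ to any of our sums. Thus
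$$W\le C\,\mathbf N(L-c)+Ce^{-c\tau}.$$
If $c\tau\ge\sigma$, then \eqref{eq:gain} gives $e^{\sigma|m|-\tau M_\gamma(b)}\le e^{\sigma-c\tau}\prod_le^{-\tau M_{i_l}}$. The last straight piece of a tree crosses $I$ at most once. Applying Lemma \ref{lem:jumps} and letting $n\to\infty$, we obtain
$$\mathbf N(L)\le e^{\sigma-c\tau}\sum_{k\ge1}W^k+Ce^{-c\tau}.$$

Fix $\eta\in(0,1)$ with $C\eta\le\frac14$, and then take $\tau$ large. If $\mathbf N(L-c)\le\eta$, then $W\le\frac12$ and so $\mathbf N(L)\le\eta$. By induction, and by \eqref{eq:gain},
\begin{equation}\label{eq:bound}
\mathbf N(\infty)\le1,\qquad M_\gamma(b)\ge c|m|\ \text{ whenever }N^\circ_\gamma(b)\ne0 .
\end{equation}
The slab weights have absolute value $1/k^2$, so both estimates in (1) follow.

It remains to bound the order of the terms of $N^\circ$ with mass at most $L$. Assume such a bound for $L-c$. In a contributing tree each leaf has mass between $c$ and $L-c$, and hence bounded order. There are at most $L/c$ leaves, and $P\le CL$ by \eqref{eq:bound}. The jumps add order at most $P$, by Lemma \ref{lem:jumps}. So the order is bounded in terms of $L$. Since $\D$ has finitely many segments of bounded order and mass, the finiteness statements follow.
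\end{proof}

\subsection{Construction of the complex structure}\label{sec:glue}
Put $\eps=1$, $r=t^{-1/4}$ and $\varrho=t^{-1/2}$. We call a quantity \emph{negligible} if it is $O(e^{-ct^{3/4}})$ for some $c>0$. This property survives multiplication by powers of $t$.

\subsubsection{Convergent ordered products}
Let $b_0$ be a generic point outside the discs $|u|\le r$, and let $D$ be the ball of radius $10\varrho$ about it. Suppose a wall of charge $\gamma$ and nonzero weight passes through $b\in2D$. Then $M_\gamma$ varies over $2D$ by $o(1)M_\gamma(b)$, uniformly as $t\to\infty$. For $N^\circ$ this follows from \eqref{eq:bound} and $|dM_\gamma|\le C|m|\log t$. For a slab it follows from $\varrho=o(r)$. Hence
\begin{equation}\label{eq:small}
|m|\,|z^\gamma|\le e^{-(1-o(1))\,tM_\gamma(b)}
\end{equation}
at all points of $\mathcal T$ within distance $2$ of $X_t|_D$, measured in the coordinates $w$.

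A wall acts on $\mathcal T$ by the symplectic map $w\mapsto w\pm Nz^\gamma\partial_m$. Join generic points $b,b'\in D$ by a path in $2D$ made of a bounded number of generic segments. By \eqref{eq:bound}, \eqref{eq:small} and Cauchy's estimates, the $C^1$-distances from the identity of the maps met along the path have a negligible sum. Their ordered composition therefore converges within distance $1$ of $X_t|_D$. The limit $g_{bb'}$ is holomorphic, symplectic and negligibly close to the identity. Our convention is that transport from $b$ to $b'$ sends a function $F$ to $F\circ g_{bb'}$.

\begin{lemma}\label{lem:cocycle}
The map $g_{bb'}$ does not depend on the path, and $g_{bb'}\circ g_{b'b''}=g_{bb''}$.
\end{lemma}

\begin{proof}
Take a closed path, and replace each $z^\gamma$ by $e^{-\lambda M_\gamma(b_0)}z^\gamma$, with $\re\lambda\ge0$. The composition $G_\lambda$ is bounded and continuous in $\lambda$, and holomorphic for $\re\lambda>0$.

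Omitting the factors with $M_\gamma(b_0)>L$ changes $G_\lambda$ by $O(e^{-L\re\lambda})$. What remains is a convergent power series in finitely many exponentials $e^{-\lambda M_\gamma(b_0)}$. Every wall through a point $b$ enclosed by the path satisfies $M_\gamma(b_0)\ge\frac12M_\gamma(b)$. So consistency of $\D$ up to mass $2L$ shows that all terms with exponent in $(0,L]$ cancel. Thus $G_\lambda-\mathrm{id}=O(e^{-L\re\lambda})$ for every $L$. A bounded holomorphic function on a half-plane with this decay vanishes, so $G_0=\mathrm{id}$.
\end{proof}

\subsubsection{The solution $\Xi_t$ and its explicit form}
We require the semi-flat coordinate to be the average of the holomorphic coordinates of the nearby chambers. Let $x\in X_t$ lie over a point $b$ within $5\varrho$ of $b_0$. Define $\varphi_{b_0}(x)$ to be the solution $y$ near $w(x)$ of
\begin{equation}\label{eq:average}
w(x)=y+\int K_t(b,b')\big(g_{b'b_0}(y)-y\big)\,db' .
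\end{equation}
By the contraction principle the solution exists, is unique, and is smooth in $x$. The difference $\varphi_{b_0}-w$ is negligible with all derivatives, so $\varphi_{b_0}$ is a chart.

The right side of \eqref{eq:average} is the mean of the points $g_{b'b_0}(y)$. By Lemma \ref{lem:cocycle} and uniqueness,
$$\varphi_{b_1}=g_{b_1b_0}\circ\varphi_{b_0}$$
on overlaps. These charts define a complex structure with a holomorphic symplectic form. Its Beltrami differential $\Xi_t$ is determined by $\bar\partial\varphi_{b_0}=\Xi_t(\varphi_{b_0})$. It satisfies \eqref{eq:ks} because the structure is integrable.

If $2D$ misses $\mathcal W_L$, then \eqref{eq:bound} and \eqref{eq:small} give $g_{b'b_0}-\mathrm{id}=O(e^{-L't})$ for every $L'<L$. The same bound then holds for $\varphi_{b_0}-w$ and its derivatives. This proves (3).

For (4), choose $b_0$ within $\varrho$ of $b$, on the negative side of the wall. Given $L$, the walls of mass at most $L+1$ near $b$ lie on a single line and have constant weights. Up to $O(e^{-Lt})$, the map $g_{b'b_0}$ is therefore the identity for $b'$ on the negative side, and $y\mapsto y-v(y)$ for $b'$ on the positive side. The field $v$ is constant along $\partial_{m_0}$, so \eqref{eq:average} gives
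$$\varphi_{b_0}=w+\chi_t\,v(w)+O(e^{-Lt}),$$
with derivatives. The main term $y$ satisfies $\bar\partial y=\bar\partial\chi_t\otimes v$ and $v(y)=(1+v(\chi_t))\,v$. This proves (4).

\subsubsection{The singular fibres}
Fix $p\in\Delta$ and consider the annulus $R=\{r<|u|<3r\}$. Let $R^\pm$ be its halves $\pm\im u\ge0$, each enlarged by $\varrho$.

For a generic $b\in R$ with $\pm\im u(b)>0$, define $g_{\pm,b}$ using a generic polygonal path from $p$ to $b$ that stays on one side of the slab and within distance $O(r\log t)$ of $p$. It crosses only walls of $N^\circ$. On this neighbourhood their masses vary by $o(1)|m|$, so \eqref{eq:small} holds for them over the ball about $b$. The product therefore converges as before.

The proof of Lemma \ref{lem:cocycle} applies to loops through $p$, because up to any given mass only the slab meets a small neighbourhood of $p$. For loops on one side of the slab, it shows that the maps $g_{\pm,b}\circ\varphi_b$ patch to maps $\varphi^\pm$ on $X_t|_{R^\pm}$, negligibly close to $w$. For loops enclosing the part of the slab between $p$ and $b$, it shows that $\varphi^+$ and $\varphi^-$ are related by \eqref{eq:jump}. At $\eps=1$ the two formulas in \eqref{eq:jump} agree. Hence
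$$z=z^e\circ\varphi^\pm,\qquad U=z^f\circ\varphi^+,\qquad V=z^{-f}\circ\varphi^-$$
satisfy $UV=1+z$ on both components of the overlap. They define a local biholomorphism $\Psi:X_t|_R\to\mathcal Y$ for the deformed structure. It identifies our symplectic form with $d\log z\wedge d\log U$, which is holomorphic and nowhere zero on $\mathcal Y$.

We claim that $\Psi$ is injective. We have $\partial M_f/\partial\im u=-\im\varpi\le-1$. So $w$ embeds each $X_t|_{R^\pm}$, with Lipschitz constants in both directions bounded by powers of $t$. Hence $\varphi^\pm$ is injective. Now suppose that points over $u$ and $u'$, with $\im u\ge0\ge\im u'$, have the same image. Then $\re u-\re u'$ is negligible, and $|UV|\le1+|z|$ gives
$$M_f(u')-M_f(u)\le\max(0,-\re u)+O(1/t).$$
When $u$ and $u'$ are the two limits at one point of the real axis, the left side equals $\max(0,-\re u)$, by the monodromy formula. It increases at rate at least $1$ in $|\im u|$ and in $|\im u'|$. So both imaginary parts are $O(1/t)$. Both points then lie over $R^+$, and they coincide.

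Thus $\Sigma=\Psi(X_t|_{|u|=2r})$ is a closed connected hypersurface in $\mathcal Y$. Since $\mathcal Y$ is a smooth affine surface, $H_3(\mathcal Y;\Z/2)=0$, and $\Sigma$ bounds a compact domain $\mathcal C$. Consider the proper ray $\{z=-1,\ V=0,\ U\ge0\}$. It misses the image of $X_t|_{R^-}$, where $V\ne0$. Comparing $\varphi^+$ with $w$ shows that it crosses $\Sigma$ exactly once, transversally, from the side $|u|<2r$ to the side $|u|>2r$. Therefore $\mathcal C$ lies on the inner side and contains the point $(0,0,-1)$.

Attaching the domains $\mathcal C$ to $X_t|_{B_t}$ by $\Psi$ gives a compact complex surface with a holomorphic symplectic form. The circle action $(U,V,z)\mapsto(e^{is}U,e^{-is}V,z)$ has the single fixed point $(0,0,-1)$, of index one. Along $\Sigma$ its generator is negligibly close to the rotation of the fibres of $X_t$ that fixes $\theta(e)$, which is nonzero and tangent to $\Sigma$. By the Poincar\'e--Hopf theorem, $\mathcal C$ has Euler number $1$. The torus bundle has Euler number $0$, so the surface has Euler number $24$.

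A compact complex surface with trivial canonical bundle is a torus, a primary Kodaira surface or a K3 surface \cite{bhpv}. The first two have Euler number zero. This proves (2) and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
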